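\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\hT}{\widehat T}
\newcommand{\hS}{\widehat S}
\newcommand{\tr}{\operatorname{tr}}
\title{PAIRWISE INDEPENDENT JOININGS,\\ SPECTRAL MULTIPLICITY,\\ AND COMPLEXITY OF MIXING SYSTEMS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Del Junco and Rudolph asked whether pairwise independent copies of a weakly mixing automorphism of zero entropy must be jointly independent. We prove that they are for every mixing automorphism of polynomial complexity, and for every mixing automorphism with no countable Lebesgue component in its spectrum. The first class contains the mixing smooth systems with polynomial growth of derivatives and the mixing Arnold and Kochergin flows. The second contains all mixing automorphisms of finite spectral multiplicity, and no weaker assumption on a mixing spectrum suffices. We also show that a mixing automorphism disjoint from automorphisms of either kind is disjoint from all their joinings. The proofs use mixing of all orders, which is now known to follow from mixing.
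\end{abstract}

\section{Introduction}

Let $T$ be an automorphism of a Lebesgue probability space $(X,\mu)$, and write $\hT f=f\circ T$. A joining of several automorphisms is \emph{pairwise independent} if all its two-dimensional marginals are product measures. One calls $T$ \emph{pairwise independently determined} (PID) if every pairwise independent joining of finitely many copies of $T$ is the product measure. Bernoulli shifts and irrational rotations are not PID. Del Junco and Rudolph \cite{dJR} asked whether every weakly mixing automorphism of zero entropy is PID.

A nontrivial pairwise independent joining of three copies of $T$ gives a nonzero operator intertwining $\hT|H$ with $\hT\otimes\hT|H\otimes H$, where $H$ is the space of functions of zero mean. No such operator exists if the spectral type $\sigma$ of $\hT|H$ is disjoint from $\sigma*\sigma$. This is the case for the mixing automorphisms constructed by Ryzhikov \cite{Ry99} in connection with Rokhlin's problem on homogeneous spectrum. More generally, Host \cite{Host} proved that weakly mixing automorphisms with singular spectrum are PID.

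Outside the singular case, the property has been obtained from a special structure of the system or of its joinings. Examples are horocycle flows \cite{Ratner}, mixing automorphisms of finite rank \cite{Ry93}, quasi-simple flows \cite{RT} (among them the surface flows with a shearing property studied in \cite{FK,KKU}), and multiply mixing automorphisms with two-fold minimal self-joinings (see \cite{Ry26}). Joinings given by a coordinatewise rule are treated in \cite{JR}.

Two recent preprints bear on the question. The first solves Rokhlin's multiple mixing problem: \emph{every mixing automorphism is mixing of all orders} \cite{OA1}. This does not decide the PID property, as Bernoulli shifts show. The second constructs an automorphism with simple Lebesgue spectrum \cite{OA2}. Thus mixing automorphisms of finite multiplicity are not all covered by Host's theorem.

We consider two classes of automorphisms. For a measurable set $A\subset X$, a number $\varepsilon>0$ and a finite set $\Phi\subset\Z$, let $N(A,\varepsilon,\Phi)$ be the least size of a collection of words in $\{0,1\}^\Phi$ with the following property: for all $x$ outside a set of measure at most $\varepsilon$, the word $(1_A(T^nx))_{n\in\Phi}$ differs from one of them in at most $\varepsilon\,\#\Phi$ places. We say that $T$ has \emph{polynomial complexity} if for all $A$ and $\varepsilon$ there is $d$ such that
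$$N(A,\varepsilon,\Phi)\le(\#\Phi)^d$$
for some finite sets $\Phi$ of arbitrarily large cardinality. For intervals $\Phi$ these numbers were introduced in \cite{Fer,KT}; other sets are allowed here as well. We say that $T$ has a \emph{countable Lebesgue component} if the absolutely continuous part of $\hT$ has infinite multiplicity at Lebesgue almost every point of the circle.

Call $T$ \emph{thin} if it has polynomial complexity, or if it is ergodic and has no countable Lebesgue component. Our main result is the following.

\begin{quote}\it
Let automorphisms $T,S,R$ of spaces $X,Y,Z$ be joined, where $T$ is thin, $S$ is mixing of all orders, and $R$ is arbitrary. If $Y$ is independent of $X$ and independent of $Z$, then $Y$ is independent of the pair $(X,Z)$. In particular, every thin automorphism that is mixing of all orders is PID.
\end{quote}

By \cite{OA1}, ``mixing of all orders'' may be replaced by ``mixing'' here and in all statements below. This replacement is our only use of \cite{OA1}.

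The two cases are proved in \S\S3, 4. Both follow from one estimate (\S2): if many almost orthogonal functions on $Y$ correlate with the pair $(X,Z)$, then they do so through a subspace of $L_2(X)$ of proportionally large dimension. In \S5 we deduce the statements on joinings of higher order and on disjointness. The general question of del Junco and Rudolph is not settled here. In particular, our results extend Host's theorem only within the class of mixing automorphisms.

Throughout, $T,S,R$ act on $(X,\mu)$, $(Y,\nu)$, $(Z,m)$, and $\lambda$ is a joining of them. Functions on these spaces are regarded as functions on $(X\times Y\times Z,\lambda)$. In \S\S2--4 we assume that
\begin{equation}\label{ind}
Y\text{ is independent of }X,\qquad Y\text{ is independent of }Z.
\end{equation}
Nothing is assumed about the joint distribution of $X$ and $Z$. As in Ryzhikov's work on joinings, we study $\lambda$ through operators. For $G\in L_2(\nu)$ put
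$$A_G\colon L_2(\mu)\to L_2(m),\qquad A_GF=\E(GF\mid Z).$$
By (\ref{ind}), $\|A_G\|\le\|G\|$ and $A_G^*h=\E(\overline Gh\mid X)$. The invariance of $\lambda$ gives
\begin{equation}\label{inv}
\|A_{\hS^nG}\hT^nF\|=\|A_GF\|,\qquad n\in\Z.
\end{equation}
Unmarked norms are $L_2$-norms.

\section{Almost orthogonal families of functions}

The first lemma does not involve the dynamics. It is an analogue of the Pl\"unnecke inequality, and the use of extremal vectors recalls Petridis's proof of that inequality \cite{Pet}. The last step is the usual estimate of the rank of a matrix by its trace.

\begin{lemma}\label{dim}
Let $V\subset L_2(\mu)$ be a finite-dimensional subspace, let $\delta>0$, $D\ge1$, and let $G_s$, $s\in\Sigma$, be a finite family in the unit ball of $L_2(\nu)$. Suppose that for every $s$
\begin{itemize}
\item[\rm(a)] the restriction of $A_{G_s}$ to $V$ has norm at least $\delta$;
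\item[\rm(b)] there are at most $D$ indices $t\in\Sigma$ with $|\langle G_s,G_t\rangle|>\delta^2/2$.
\end{itemize}
Then
$$\dim V\ge\frac{\delta^8\,\#\Sigma}{2D}.$$
\end{lemma}

\begin{proof}
By (\ref{ind}), multiplication of functions embeds $L_2(\nu)\otimes L_2(\mu)$ and $L_2(\nu)\otimes L_2(m)$ isometrically in $L_2(\lambda)$. So the formulas
$$P(G\otimes F)=\E(GF\mid Z),\qquad Q(G\otimes h)=\E(Gh\mid X)$$
define contractions on these tensor products. Let $\Pi$ be the orthogonal projection onto $V$. The operator
$$J=\Pi\,Q\,(I\otimes P)\colon\ L_2(\nu)\otimes L_2(\nu)\otimes L_2(\mu)\to V$$
is a contraction, and
$$J(\overline G\otimes G\otimes F)=\Pi A_G^*A_GF.$$

Let $\delta_s\ge\delta$ be the norm of $A_{G_s}$ on $V$. Choose a unit vector $v_s\in V$ with $\Pi A_{G_s}^*A_{G_s}v_s=\delta_s^2v_s$. Then
$$v_s=Jw_s,\qquad\text{where}\quad w_s=\delta_s^{-2}\,\overline{G_s}\otimes G_s\otimes v_s.$$
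Let $\Gamma$ and $\Gamma'$ be the Gram matrices of the families $(v_s)$ and $(w_s)$. The same contraction $J$ serves for all $s$, so $0\le\Gamma\le\Gamma'$ as Hermitian forms. Hence
$$\tr\Gamma'^2-\tr\Gamma^2=\tr\bigl((\Gamma'-\Gamma)(\Gamma'+\Gamma)\bigr)\ge0,$$
and therefore
$$\tr\Gamma^2\le\sum_{s,t}|\langle w_s,w_t\rangle|^2
\le\delta^{-8}\sum_{s,t}|\langle G_s,G_t\rangle|^4\,|\langle v_s,v_t\rangle|^2 .$$
The pairs with $|\langle G_s,G_t\rangle|>\delta^2/2$ contribute at most $\delta^{-8}D\,\#\Sigma$ to the right-hand side. The remaining pairs contribute at most $\frac1{16}\tr\Gamma^2$. Thus
$$\tr\Gamma^2\le2\delta^{-8}D\,\#\Sigma .$$
Finally, $\Gamma$ has rank at most $\dim V$ and trace $\#\Sigma$. The Cauchy--Schwarz inequality for its eigenvalues gives $(\#\Sigma)^2\le\dim V\cdot\tr\Gamma^2$.
\end{proof}

Mixing of all orders supplies large families satisfying (b). Recall that it means
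$$\int\prod_{i=1}^k\varphi_i\circ S^{n_i}\,d\nu\to\prod_{i=1}^k\int\varphi_i\,d\nu$$
for all $k$ and all bounded $\varphi_i$, as $|n_i-n_l|\to\infty$ for all $i\ne l$. For $u=(u_1,\dots,u_j)\in\Z^j$ and bounded functions $f,g,h$ on $X,Y,Z$ we write
$$f_u=\prod_{i=1}^jf\circ T^{u_i},\qquad g_u=\prod_{i=1}^jg\circ S^{u_i},\qquad h_u=\prod_{i=1}^jh\circ R^{u_i}.$$
Call $u$ \emph{$K$-separated} if $|u_i-u_l|>K$ for $i\ne l$. For a finite set $\Phi\subset\Z$, the proportion of vectors in $\Phi^j$ that are not $K$-separated is at most $j^2(2K+1)/\#\Phi$.

\begin{lemma}\label{mix}
Let $S$ be mixing of all orders, and let $g$ be a real function with $|g|\le1$ and $\int g\,d\nu=0$. For all $j\ge1$ and $\eta>0$ there are $K$ and $D$ such that, for every $K$-separated $u\in\Z^j$,
$$\#\{u'\in\Z^j:\ |\langle g_u,g_{u'}\rangle|>\eta\}\le D.$$
\end{lemma}

\begin{proof}
There is an integer $K_0$ such that
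$$\Bigl|\int\prod_{i=1}^{2j}g\circ S^{n_i}\,d\nu\Bigr|\le\eta$$
whenever $|n_1-n_i|>K_0$ for all $i>1$. Indeed, otherwise there is a sequence of tuples violating the inequality along which $\min_{i>1}|n_1-n_i|\to\infty$. Pass to a subsequence on which each $n_i-n_l$ is either constant or tends to infinity in absolute value. The indices split into groups with constant differences, and $\{1\}$ is one of the groups. The integral tends to the product of the integrals corresponding to the groups. One factor is $\int g\,d\nu=0$, a contradiction.

Put $K=2K_0$. If $u$ is $K$-separated and $|\langle g_u,g_{u'}\rangle|>\eta$, then each $u_i$ lies within $K_0$ of a coordinate of $u'$. Different $i$ require different coordinates. This leaves at most $D=j!\,(2K_0+1)^j$ possibilities for $u'$.
\end{proof}

\section{The case of polynomial complexity}

In this section neither $T$ nor $R$ needs to be ergodic.

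\begin{theorem}\label{poly}
Let $S$ be mixing of all orders. Suppose that {\rm(\ref{ind})} holds and that $Y$ is not independent of $(X,Z)$. Then there are $A\subset X$ and $\varepsilon>0$ such that, for every $d$,
$$N(A,\varepsilon,\Phi)>(\#\Phi)^d$$
for all finite sets $\Phi\subset\Z$ of sufficiently large cardinality. In particular, $T$ does not have polynomial complexity.
\end{theorem}

\begin{proof}
There are sets $A\subset X$, $B\subset Y$, $C\subset Z$ such that
$$c=\int fgh\,d\lambda>0,\qquad\text{where}\quad f=1_A,\quad g=\pm(1_B-\nu(B)),\quad h=1_C.$$
Put $\varepsilon=c/4$. Note that $\varepsilon$ is chosen before $d$.

Fix $\Phi$ and take $N=N(A,\varepsilon,\Phi)$ words as in the definition. Assign to each $x$ the first of these words that is nearest to $(f(T^nx))_{n\in\Phi}$, and denote it by $(f^{(n)}(x))_{n\in\Phi}$. This divides $X$ into at most $N$ parts. Let $V$ be the space of functions that are constant on each part. Then $\dim V\le N$, all products of the functions $f^{(n)}$ belong to $V$, and
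$$\frac1{\#\Phi}\sum_{n\in\Phi}\int|f^{(n)}-f\circ T^n|\,d\mu\le2\varepsilon.$$
Since $\lambda$ is invariant, the real function
$$a=\frac1{\#\Phi}\sum_{n\in\Phi}f^{(n)}\cdot(g\circ S^n)\cdot(h\circ R^n)$$
satisfies $\int a\,d\lambda\ge c-2\varepsilon=c/2$.

Let $j>d$ be a positive even integer, and put $\delta=\frac12(c/2)^j$. By Jensen's inequality, $\int a^j\,d\lambda\ge2\delta$. Expanding the power, we get
$$\frac1{(\#\Phi)^j}\sum_{u\in\Phi^j}\int F_u\,g_u\,h_u\,d\lambda\ge2\delta,\qquad F_u=\prod_{i=1}^jf^{(u_i)}\in V.$$
Each integral is at most $1$. So at least $\delta(\#\Phi)^j$ of them are at least $\delta$. The integrals equal $\langle A_{g_u}F_u,h_u\rangle$, and $\|F_u\|,\|h_u\|\le1$. For these $u$, therefore, $A_{g_u}$ has norm at least $\delta$ on $V$.

Take $K$ and $D$ from Lemma~\ref{mix} for this $j$ and $\eta=\delta^2/2$. They do not depend on $\Phi$. Let $\Sigma$ consist of the $K$-separated vectors among those just found. If $\#\Phi$ is large, then $\#\Sigma\ge\frac\delta2(\#\Phi)^j$. Lemma~\ref{dim}, applied to the family $(g_u)_{u\in\Sigma}$, gives
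$$N\ge\dim V\ge\frac{\delta^9}{4D}(\#\Phi)^j .$$
This exceeds $(\#\Phi)^d$ for large $\#\Phi$.
\end{proof}

\noindent{\bf Remarks.}
(i) A measure-preserving diffeomorphism of a compact manifold with $\|DT^n\|\le Cn^k$ for $n\ge1$ has polynomial complexity. Indeed, the orbits of points at distance less than $L^{-k-1}$ stay $O(1/L)$-close for $0\le n<L$. It remains to approximate $1_A$ in $L_1$ by a continuous function and to apply Markov's inequality to the ergodic averages of the error. This covers the time-one maps of smooth time changes of linear flows on tori, of nilflows, and of unipotent flows on compact homogeneous spaces. For mixing examples see \cite{Fay,AFRU}.

(ii) The same argument applies to a special flow over an interval exchange, provided that the roof function $r$ is integrable, bounded away from zero, and satisfies $|r'(x)|\le C\operatorname{dist}(x,\mathcal D)^{-k}$ off a finite set $\mathcal D$. We may take $k\ge1$ and include the discontinuities of the exchange in $\mathcal D$. Outside a set of measure $O(1/L)$, the first $O(L)$ iterates of a base point stay at distance at least $L^{-2}$ from $\mathcal D$. Moving such a point by $L^{-2k-3}$ does not change its itinerary and changes the ergodic sums of $r$ by $o(1)$. This includes the flows of Arnold and Kochergin type \cite{Koch,FK,KKU} on surfaces of any genus.

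A joining of flows is also a joining of their time-one maps. So by Theorem~\ref{add} below, all flows in (i) and (ii) that are mixing are PID. No arithmetic condition or shearing property is required beyond what gives mixing.

(iii) The proof of Theorem~\ref{poly} works equally for $\Z^2$-actions. For them, polynomial complexity cannot be replaced by zero entropy. The $\times2,\times3$ action on the dual group of $\Z[1/6]$ has zero entropy and is mixing of all orders \cite{SW}. The Haar measure on $\{x+y+z=0\}$ is a nontrivial pairwise independent joining of three copies of it.

\section{The case of finite spectral multiplicity}

We identify the circle with $\mathbb R/\Z$ and write $|U|$ for the Lebesgue measure of a Borel set $U$. For a bounded Borel function $\varphi$ on the circle, $\varphi(\hT)$ is the operator given by the spectral theorem. The spectral measure of a vector $F$ is denoted by $\sigma_F$.

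We first transfer Lemma~\ref{dim} to invariant subspaces. The role of dimension is now played by the total length of the sets that carry the spectrum.

\begin{lemma}\label{spec}
Let $F_1,\dots,F_r$ belong to an orthogonal sum of finitely many cyclic subspaces of $\hT$, whose spectral measures $\sigma_1,\dots,\sigma_p$ are concentrated on Borel sets $U_1,\dots,U_p$. Let $G_1,\dots,G_r\in L_2(\nu)$, $\delta>0$ and $D\ge1$. Suppose that for every $i$
\begin{itemize}
\item[\rm(a)] $\|F_i\|\le1$, $\|G_i\|\le1$ and $\|A_{G_i}F_i\|\ge2\delta$;
\item[\rm(b)] there are at most $D$ pairs $(i',n)$, $n\in\Z$, with $|\langle G_i,\hS^nG_{i'}\rangle|>\delta^2/2$.
\end{itemize}
Then
$$\sum_{l=1}^p|U_l|\ge\frac{\delta^9r}{12\pi D}.$$
\end{lemma}

\begin{proof}
Identify the sum of the cyclic subspaces with $\bigoplus_lL_2(\sigma_l)$, where $\hT$ acts as multiplication by $e^{2\pi i\theta}$. Choose compact sets $C_l\subset U_l$ such that every $F_i$ is within $\delta/3$ of $\bigoplus_lL_2(\sigma_l|C_l)$.

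Let $q$ be a large power of $2$, and divide the circle into $q$ equal half-open arcs. Let $V_q$ be spanned by the functions $1_{I\cap C_l}\in L_2(\sigma_l)$, where $I$ runs over these arcs and $1\le l\le p$. Since the sets $C_l$ are compact,
$$\dim V_q\le q\Bigl(\sum_l|C_l|+o(1)\Bigr),\qquad q\to\infty.$$
For large $q$, the projection $F_i'$ of $F_i$ onto $V_q$ satisfies $\|F_i-F_i'\|\le2\delta/3$ for every $i$.

Put $L=\lfloor\delta q/(6\pi)\rfloor$. For $0\le n<L$, the function $e^{2\pi in\theta}$ varies by at most $\delta/3$ on each arc. Hence $\hT^nF_i'$ is within $\delta/3$ of $V_q$, and $\hT^nF_i$ is within $\delta$ of $V_q$. If $v$ is the projection of $\hT^nF_i$ onto $V_q$, then $\|v\|\le1$, and (\ref{inv}) gives
$$\|A_{\hS^nG_i}v\|\ge2\delta-\delta=\delta.$$
Thus Lemma~\ref{dim} applies to $V_q$ and the $rL$ functions $\hS^nG_i$, $1\le i\le r$, $0\le n<L$. It gives $\dim V_q\ge\delta^8rL/(2D)$. Divide by $q$ and let $q\to\infty$.
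\end{proof}

\begin{theorem}\label{leb}
Let $S$ be mixing of all orders and let $T$ be ergodic. Suppose that {\rm(\ref{ind})} holds and that $Y$ is not independent of $(X,Z)$. Then $T$ has a countable Lebesgue component.
\end{theorem}

\begin{proof}
(1) \emph{We may assume that $\lambda$ is ergodic.} Let $m=\int m_\zeta\,d\zeta$ be the ergodic decomposition of $m$. Since $S$ is weakly mixing, the measures $\mu\times\nu$ and $\nu\times m_\zeta$ are ergodic. By uniqueness of the ergodic decomposition, almost every ergodic component of $\lambda$ has marginals $\mu\times\nu$ on $X\times Y$ and $\nu\times m_\zeta$, for some $\zeta$, on $Y\times Z$. So it satisfies (\ref{ind}), with the same $\mu$ and $\nu$. If $Y$ were independent of $(X,Z)$ in almost every component, it would be so in $\lambda$. We replace $\lambda$ by a component in which it is not.

Now choose real functions $g$ on $Y$ and $h$ on $Z$ such that $|g|,|h|\le1$, $\int g\,d\nu=0$ and
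$$f=\E(gh\mid X)\ne0 .$$
The function $f$ is real and $|f|\le1$.

\smallskip
(2) \emph{For some $j\ge2$, the convolution power $\tau=\sigma_f^{*j}$ is equivalent to Lebesgue measure.} Let $|U|=0$ and $F=1_U(\hT)f$. Then
$$\|A_gF\|\ge|\langle A_gF,h\rangle|=|\langle F,f\rangle|=\|F\|^2 .$$
If $F\ne0$, apply Lemma~\ref{spec} with $r=p=1$, $F_1=F$, $G_1=g$ and $2\delta=\|F\|^2$. Condition (b) holds for some $D$ because $S$ is mixing. We get $|U|>0$, a contradiction. So $\sigma_f$ is absolutely continuous.

Let $b$ be the minimum of $1$ and the density of $\sigma_f$. The function $b*b$ is continuous and positive on some arc. A sufficiently high convolution power of it is positive everywhere. This proves the claim, and we fix such a $j$.

\smallskip
(3) For $u\in\Z^j$ define a complex measure on the circle by
$$\rho_u(U)=\int\bigl(1_U(\hT)f_u\bigr)\,g_u\,h_u\,d\lambda=\langle A_{g_u}1_U(\hT)f_u,\,h_u\rangle .$$
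Its total variation is at most $1$. Let $\rho^L$ be the average of $\rho_u$ over $u\in\{0,\dots,L-1\}^j$. \emph{We claim that}
\begin{equation}\label{set}
\rho^L(E)\to\tau(E)\quad\text{\it for every Borel set }E,\qquad L\to\infty .
\end{equation}

Write $W=T\times S\times R$ and $\psi_n=(f\circ T^n)\,g\,h$. By the ergodic theorem,
$$\int e^{2\pi in\theta}\,d\rho^L(\theta)=\int\Bigl(\frac1L\sum_{k=0}^{L-1}\psi_n\circ W^k\Bigr)^jd\lambda\ \longrightarrow\ \Bigl(\int\psi_n\,d\lambda\Bigr)^j=\langle\hT^nf,f\rangle^j .$$
Hence $\rho^L\to\tau$ weakly.

To pass from continuous functions to Borel sets, fix $\varepsilon\in(0,1)$. Put $\delta=\varepsilon/2$, take $K,D$ from Lemma~\ref{mix} with $\eta=\delta^2/2$, and put $\beta=\delta^9/(12\pi D)$. Suppose that $u$ is $K$-separated and $|\rho_u|(U)\ge\varepsilon$. There is a Borel function $\varphi$ with $|\varphi|\le1_U$ and $\int\varphi\,d\rho_u\ge\varepsilon$. The vector $F=\varphi(\hT)f_u$ has spectral measure concentrated on $U$, and $\|A_{g_u}F\|\ge2\delta$. Moreover,
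$$\hS^ng_u=g_{u+(n,\dots,n)},$$
so at most $D$ integers $n$ satisfy $|\langle g_u,\hS^ng_u\rangle|>\delta^2/2$. Lemma~\ref{spec} with $r=p=1$ gives $|U|\ge\beta$.

The proportion of vectors $u$ that are not $K$-separated tends to zero. Therefore
$$\limsup_{L\to\infty}|\rho^L|(U)\le\varepsilon\qquad\text{whenever }|U|<\beta .$$
By Lusin's theorem, there is a continuous function with values in $[0,1]$ that coincides with $1_E$ outside a set $U$ with $|U|<\beta$ and $\tau(U)<\varepsilon$. Weak convergence now gives $\limsup_L|\rho^L(E)-\tau(E)|\le2\varepsilon$. This proves (\ref{set}).

\smallskip
(4) Suppose that $T$ has no countable Lebesgue component. Then there are an integer $M\ge0$ and a set $E$ with $|E|>0$ on which the absolutely continuous part of $\hT$ has multiplicity at most $M$. By (2), $\alpha=\tau(E)>0$. Put $\delta=\alpha/8$ and take $K,D$ from Lemma~\ref{mix} with $\eta=\delta^2/2$.

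For large $L$, (\ref{set}) gives $\operatorname{Re}\rho^L(E)\ge\alpha/2$. Since $|\rho_u(E)|\le1$, at least $\alpha L^j/4$ vectors $u\in\{0,\dots,L-1\}^j$ satisfy
$$\operatorname{Re}\rho_u(E)\ge\alpha/4=2\delta .$$
For large $L$, at least $\alpha L^j/8$ of these vectors are $K$-separated. A coset of the subgroup $\Z(1,\dots,1)$ contains at most $L$ of them. So we can select $u^1,\dots,u^r$ among them, lying in different cosets, with
$$r\ge\alpha L^{j-1}/8 .$$

Put $F_i=1_E(\hT)f_{u^i}$ and $G_i=g_{u^i}$. Condition (a) of Lemma~\ref{spec} holds by the definition of $\rho_u$. Different pairs $(i',n)$ give different vectors $u^{i'}+(n,\dots,n)$, so condition (b) follows from Lemma~\ref{mix}.

The invariant subspace generated by $F_1,\dots,F_r$ has its spectral type concentrated on $E$. Its absolutely continuous part is therefore an orthogonal sum of at most $M$ cyclic subspaces. Its singular part is an orthogonal sum of at most $r$ cyclic subspaces, each carried by a set of Lebesgue measure zero. Lemma~\ref{spec} yields
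$$M\ge\frac{\delta^9r}{12\pi D}\ge\frac{\delta^9\alpha}{96\pi D}\,L^{j-1}.$$
Here $M,\delta,\alpha,D$ do not depend on $L$, and $j\ge2$. For large $L$ this is a contradiction.
\end{proof}

\noindent{\bf Remarks.}
(i) Together with Theorem~\ref{add} below, this shows that every mixing automorphism of finite spectral multiplicity is PID, whatever its spectral type. An example is the automorphism with simple Lebesgue spectrum from \cite{OA2}. The multiplicity need only be finite on a set of positive Lebesgue measure.

(ii) The spectral condition is the best possible. Let $T$ have a countable Lebesgue component, and let $B$ be the Bernoulli shift on $(\Z/2\Z)^{\Z}$ with Haar measure. Then $T\times B$ is spectrally isomorphic to $T$. It is not PID: join three copies of $B$ by the relation $x+y+z=0$, and let the three copies of $T$ be independent of them and of each other. Thus \emph{the spectrum of a mixing automorphism forces the PID property if and only if it has no countable Lebesgue component.}

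\section{On joinings of higher order and disjointness}

Theorems \ref{poly} and \ref{leb} place no restriction on the third system, so they can be applied repeatedly.

\begin{theorem}\label{add}
Consider a joining of automorphisms $S,R,T_1,T_2,\dots$ of spaces $Y,Z,X_1,X_2,\dots$, where $S$ is mixing of all orders and all $T_i$ are thin. If $Y$ is independent of $Z$ and of each $X_i$, then $Y$ is independent of $(Z,X_1,X_2,\dots)$.

In particular, a thin automorphism that is mixing of all orders is PID.
\end{theorem}

\begin{proof}
Suppose that $Y$ is independent of $(Z,X_1,\dots,X_{k-1})$. Take this joining as the third system and $T_k$ as the first one in Theorem~\ref{poly} or Theorem~\ref{leb}. We find that $Y$ is independent of $(Z,X_1,\dots,X_k)$. The first assertion follows by induction.

For the second, take a pairwise independent self-joining and let $Z$ be a single point. By the first assertion, each coordinate is independent of the collection of all the others. So the joining is the product measure.
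\end{proof}

Two of the joined systems may be completely arbitrary. The reduction by relative products used to see this is standard; compare \cite{dJR,Ry93}.

\begin{theorem}\label{two}
Let $n\ge3$, and suppose that at least $n-2$ of the automorphisms $T_1,\dots,T_n$ are thin and mixing of all orders. Then every pairwise independent joining of $T_1,\dots,T_n$ is the product measure.
\end{theorem}

\begin{proof}
Let first $n=3$. Denote the spaces by $X,Y,Z$, where the automorphism $S$ of $Y$ is thin and mixing of all orders. If the joining $\lambda$ is not the product, there are real bounded functions $f,g,h$ of zero mean with $\int fgh\,d\lambda\ne0$.

Take two copies $(x,y)$, $(x',y')$ of the first two coordinates, conditionally independent given $z$. Each of $x,y$ is independent of $z$, and hence of $(x',y')$; the same holds with the two copies interchanged. So any three of $x,y,x',y'$ are independent, while
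$$\E\bigl[f(x)f(x')g(y)g(y')\bigr]=\|\E(fg\mid Z)\|^2>0 .$$

Next take two copies $(y_1,y_2)$, $(y_3,y_4)$ of $(y,y')$, conditionally independent given $(x,x')$. Each $y_i$ is independent of $(x,x')$. Hence $y_1,\dots,y_4$ form a pairwise independent self-joining of $S$. But
$$\E\bigl[g(y_1)g(y_2)g(y_3)g(y_4)\bigr]=\bigl\|\E\bigl(g(y)g(y')\mid x,x'\bigr)\bigr\|^2>0,$$
which contradicts Theorem~\ref{add}.

For $n>3$ we use induction, so any $n-1$ of the coordinates are independent. Let $Y$ be a coordinate that is thin and mixing of all orders, let $X$ be another coordinate, and let $Z$ consist of the remaining ones. This triple is pairwise independent, and the case $n=3$ applies.
\end{proof}

Recall that two automorphisms are \emph{disjoint} if their only joining is the product measure \cite{Fur}. In general, disjointness is not inherited by joinings. Lema\'nczyk and Parreau \cite{LP} found an automorphism that is disjoint from all weakly mixing ones and has a self-joining without this property. For related questions on mixing see \cite{FMZ}.

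\begin{corollary}
Let $S$ be mixing of all orders.
\begin{itemize}
\item[\rm(1)] If $S$ is disjoint from an automorphism $R$ and from thin automorphisms $T_1,T_2,\dots$, then it is disjoint from every joining of $R,T_1,T_2,\dots$
\item[\rm(2)] $S$ is disjoint from a thin automorphism $T$ if and only if it has no nontrivial factor in common with any joining of countably many copies of $T$.
\item[\rm(3)] If $S$ is itself thin and is disjoint from two arbitrary automorphisms, then it is disjoint from their direct product.
\end{itemize}
\end{corollary}

\begin{proof}
Assertions (1) and (3) follow from Theorems \ref{add} and \ref{two}, respectively. The ``only if'' part of (2) follows from (1).

The ``if'' part holds for all automorphisms \cite{LPT}; we recall the argument. Given a nontrivial joining of $T$ and $S$, take a bounded function $f$ on $X$ for which $\E(f\mid Y)$ is not constant. Let $x_1,x_2,\dots$ be copies of $x$, conditionally independent given $y$. The averages $k^{-1}\sum_{i\le k}f(x_i)$ converge to $\E(f\mid Y)$. So this function generates a nontrivial factor of $S$ which is also a factor of the joining $(x_1,x_2,\dots)$.
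\end{proof}

\noindent{\bf Remark.}
A mixing counterexample to the question of del Junco and Rudolph would have to have a countable Lebesgue component, and also superpolynomial complexity along every sequence of finite sets of times of growing cardinality. By Remark (iii) of \S3, an argument excluding such examples has to distinguish $\Z$ from $\Z^2$. We do not know whether Theorem~\ref{two} remains true with weak mixing in place of mixing.

\end{document}
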